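\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FW}{\mathfrak{W}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RU}{\mathrm{U}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Jac}{\mathrm{Jac}}
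\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\half}{\tfrac12}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Branching laws for Arthur packets]{Branching laws for Arthur packets and non-crossing parameters of $p$-adic unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we compute the Bessel and Fourier-Jacobi multiplicities of all members of the regular Arthur packets of $p$-adic unitary groups, and obtain a product formula for their sum. This answers a question of Gan, Gross and Prasad for these packets. We deduce it from a branching law in closed form for all irreducible representations with non-crossing L-parameters. We also determine the total multiplicity of discrete co-tempered packets.
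\end{abstract}

\maketitle

\section{Introduction}

The non-tempered Gan-Gross-Prasad conjecture \cite{GGP2} makes a precise prediction only for the L-packet contained in an Arthur packet. A local component of an automorphic representation, however, may be any member of the packet. In the introduction of \cite{GGP2} the authors ask for the sum of the multiplicities over an entire packet, and for the members that contribute to it. They report that they have no conjectural answer. This paper has two aims, both for unitary groups over $p$-adic fields.

The first is to answer this question for the regular packets, from which M{\oe}glin's construction of general packets starts. The second is to prove a branching law in closed form for a larger class of irreducible representations, most of which are not of Arthur type.

\subsection{Overview of earlier work and motivation}
The tempered conjecture of \cite{GGP1} was proved for unitary groups by Beuzart-Plessis \cite{BP} and by Gan and Ichino \cite{GI}. Outside the tempered range, Soudry and Tanay \cite{ST} studied the Fourier-Jacobi models of the Langlands quotient attached to a distinguished supercuspidal representation. Liu, Ma and Shi \cite{LMS} made this local descent explicit in depth zero, and their example was the starting point of the present work.

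For general linear groups, where packets are singletons, Chan proved the non-tempered conjecture \cite{Ch1} and then found the branching law for all irreducible representations \cite{Ch2}; see also \cite{Pa}. For Bessel models of orthogonal and unitary groups, Chen, Chong and Wang \cite{CCW} recently proved that the L-packet of a relevant pair of A-parameters contains a unique distinguished pair. They also showed that relevance is necessary for co-tempered packets, but not in general. Packets of total multiplicity greater than one are constructed in \cite[\S7]{GGP2}.

\subsection{Multiplicities in Arthur packets} \label{ss-packets}
Let $E/F$ be a quadratic extension of $p$-adic fields, and let $G=\RU(V)$, $G'=\RU(V')$ be a Bessel or Fourier-Jacobi pair of any corank. For irreducible representations $\pi$ of $G$ and $\sigma$ of $G'$, let $m(\pi,\sigma)\in\{0,1\}$ be the multiplicity of the model. Let $M$ be the L-parameter of $\pi$, and put $N=\phi_\sigma^\vee\otimes\mu$. Here $\phi_\sigma$ is the L-parameter of $\sigma$, and $\mu$ is trivial in the Bessel case and is the splitting character in the Fourier-Jacobi case. We apply the same twist to A-parameters of $G'$. We say that $(\pi,\sigma)$ satisfies the \emph{root number condition} if it is labelled by the character $\eta_{M,N}$ of \cite{GGP1}, recalled in \eqref{eta}. All packets are Vogan packets.

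Let $\nu=|\cdot|_E$, and let $\rho[x,y]$ denote the indecomposable L-parameter of the segment $\rho\nu^x,\ldots,\rho\nu^y$. To a summand $\rho\boxtimes S_a\boxtimes S_b$ of an A-parameter, with $S_b$ the representation of the Arthur $\mathrm{SL}_2$, attach the \emph{block} $\sB$ and its \emph{interior} $\sB^\circ$:
\[
\sB=\{B,B+1,\ldots,A\},\quad \sB^\circ=\{B+\half,\ldots,A-\half\},\qquad B=\tfrac{a-b}{2},\quad A=\tfrac{a+b}{2}-1 .
\]
Blocks are compared only when they belong to the same $\rho$. Call an A-parameter \emph{regular} if it has good parity, $a\geq b$ for every summand, and its blocks are pairwise disjoint. We use M{\oe}glin's description of its packet (\cite{Moe}; see also \cite{Xu,At}). A member is obtained by choosing an integer $0\leq l=l(\sB)\leq b/2$ for each block, and has L-parameter
\begin{equation} \label{member}
\bigoplus_{\sB}\Big(\bigoplus_{0\leq k<l}\big(\rho[-B-k,A-k]\oplus\rho[-A+k,B+k]\big)\oplus\bigoplus_{t=B+l}^{A-l}\rho[-t,t]\Big).
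\end{equation}
Its label is any character that takes opposite values on consecutive summands $\rho[-t,t]$ of one block.

Given two regular A-parameters, call a block $\sB$ of either one \emph{covered} if $\sB^\circ$ is contained in the union of the blocks of the other. Put
\[
n(\sB)=\begin{cases} b, & \text{if $\sB^\circ$ is a block of the other parameter},\\ 2, & \text{if $\sB^\circ$ is a union of two or more such blocks},\\ 1, & \text{otherwise}.\end{cases}
\]

\begin{thm} \label{main}
Let $\Psi,\Psi'$ be regular A-parameters. If some block is not covered, then $m(\pi,\sigma)=0$ for all members $\pi,\sigma$ of their packets. If every block is covered, then $m(\pi,\sigma)=1$ if and only if the root number condition holds and
\begin{enumerate}
\item $l(\sB)-l(\sB^\circ)\in\{0,1\}$ whenever $\sB^\circ$ is a block;
\item $l(\sB)\leq1$ whenever $\sB^\circ$ is a union of two or more blocks;
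\item $l$ vanishes on all blocks to which {\rm (1)} and {\rm (2)} do not assign a value.
\end{enumerate}
Each such function $l$ comes from exactly one distinguished pair, so that
\[
\sum_{\pi\in\Pi_\Psi,\ \sigma\in\Pi_{\Psi'}}m(\pi,\sigma)=\prod_{\sB}n(\sB).
\]
\end{thm}

In a relevant pair, the summands are grouped into matched pairs $\rho\boxtimes S_a\boxtimes S_b$, $\rho\boxtimes S_a\boxtimes S_{b-1}$ and unmatched summands with $b=1$. The total multiplicity is then the product of the numbers $b$ over the matched pairs. Many non-relevant pairs have nonzero total multiplicity as well. Even so, \cite[Conjecture 7.1]{GGP2} holds for all these representations (Corollary \ref{conj71}).

We also treat the opposite extreme, where the Deligne $\mathrm{SL}_2$ acts trivially. The packet then consists of the Aubert-Zelevinsky duals of a tempered L-packet.

\begin{thm} \label{cotemp}
Let $\Psi,\Psi'$ be multiplicity free A-parameters of good parity, with $a=1$ for every summand. Their total multiplicity is $2^r$ if they form a relevant pair with $r$ matched pairs, and is $0$ otherwise.
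\end{thm}

The vanishing statement here is due to \cite{CCW} in the Bessel case.

\subsection{Non-crossing parameters} \label{ss-nc}
Consider the summands of an L-parameter that lie on a line $\rho\nu^{\BZ}$ or $\rho\nu^{1/2+\BZ}$ of good parity. We draw $\rho[-t,t]$ as a \emph{point} $t$, and $\rho[-i,j]\oplus\rho[-j,i]$, with $i<j$, as an \emph{arc} $(i,j)$.

\begin{defn}
An L-parameter is non-crossing if linked segments occur in it only on lines of good parity, and any two of its arcs $(i,j)$, $(i',j')$ on one such line are either disjoint ($j\leq i'$ or $j'\leq i$) or strictly nested.
\end{defn}

Points may have any multiplicity. Tempered parameters and the parameters \eqref{member} are non-crossing. A \emph{generization} of $(M,N)$ is a pair with the same infinitesimal parameters whose orbit contains that of $(M,N)$ in its boundary. Let $d(M,N)$ be the order of the pole of $L(s,M\otimes N^\vee)$ at $s=\half$.

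\begin{thm} \label{law}
Let $\pi,\sigma$ be irreducible. Consider the following statements.
\begin{enumerate}
\item $m(\pi,\sigma)=1$.
\item The root number condition holds, and $d(M',N')<d(M,N)$ for every generization $(M',N')$ of $(M,N)$.
\item The root number condition holds, and $M$ and $N$ control each other in the sense of Definition \ref{control}.
\end{enumerate}
Then {\rm (1)} implies {\rm (2)}. If $M$ and $N$ are non-crossing, the three statements are equivalent.
\end{thm}

Control is an elementary condition on the relative position of arcs and points.

\subsection{Remarks on the proofs}
We first reduce distinction to a local question about a sheaf of Gauss sums on the Vogan variety. This sheaf is built from the moment map that appears in \cite[\S4]{GGP2} and in relative Langlands duality \cite{BZSV}. The reduction compares two modules over a Hecke algebra, in the spirit of \cite{CS,Sh}. As in Soergel's theory, the comparison is made in codimension one.

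We then solve the local question for non-crossing parameters. Its equations are linear in the deformations that involve two arcs, but quadratic in those that involve a point. The quadratic equations are responsible for the non-relevant pairs in Theorem \ref{main}.

We rely on the local Langlands correspondence for unitary groups \cite{Mok,KMSW}, on its description by Hecke algebras \cite{AMS,So}, and on the tempered conjecture. We do not obtain a formula for general packets, whose blocks overlap. For crossing parameters, (2) does not imply (1) in Theorem \ref{law}; see Remark \ref{examples}.

\subsection{Organization of the paper}
Sections \ref{sec-P} to \ref{sec-test} carry out the reduction to the local question. Section \ref{sec-nc} proves Theorem \ref{law}, and Section \ref{sec-A} proves Theorems \ref{main} and \ref{cotemp}.

\section{Preliminaries} \label{sec-P}

\subsection{Models and root numbers}
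Let $c$ generate $\mathrm{Gal}(E/F)$. Let $\CI$ be the set of irreducible representations of the Weil group $W_E$, which we identify with the supercuspidal representations of the groups $\GL_k(E)$. For $a\in\CI$ put $a^+=a$ and $a^-=a^*=(a^c)^\vee$. The \emph{exponent} of $a$ is the real number $e$ such that $a\nu^{-e}$ is unitary.

In the Bessel case $V,V'$ are Hermitian spaces whose Witt classes differ by a fixed line, and $\mu=1$. In the Fourier-Jacobi case they are skew-Hermitian with the same Witt class, and $\mu$ is a character of $E^\times$ extending $\omega_{E/F}$. Either space may be the larger one. With $H\subset G\times G'$ and its representation $\xi$ as in \cite[\S12]{GGP1}, we put $m(\pi,\sigma)=\dim\Hom_H(\pi\boxtimes\sigma,\xi)$.

Write $\epsilon(R)=\epsilon(\half,R,\psi_E)$. The character $\psi_E$ is trivial on $F$, and is chosen together with the Whittaker data as in \cite[\S17]{GGP1}. For involutions $g,g'$ centralizing $M,N$, with $(-1)$-eigenspaces $M^g,N^{g'}$, put
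\begin{equation} \label{eta}
\eta_{M,N}(g,g')=\epsilon(M^g\otimes N^\vee)\,\epsilon(M\otimes (N^{g'})^\vee).
\end{equation}

\begin{thm}[{\cite{BP,GI}, \cite[\S19]{GGP1}}] \label{temp}
If $M,N$ are tempered, the pair labelled by $\eta_{M,N}$ belongs to a pair of spaces $V,V'$ as above. It is the only member of the packet with nonzero multiplicity.
\end{thm}

Since $\epsilon(R\oplus R^*)=1$, the character $\eta_{M,N}$ does not change when $R\oplus R^*$ is added to $M$ or $N$. Hence the first assertion holds for all L-parameters.

\subsection{The Gauss sheaf}
Fix infinitesimal parameters $\lambda=(\lambda_M,\lambda_N)$. We also write $M$ for the graded space $\bigoplus_{a\in\CI}M_a$, where $M_a=\Hom_{W_E}(a,\lambda_M)$, and likewise for $N$. These spaces carry forms which pair degree $a$ with degree $a^*$. On each set of degrees $a\nu^{\BZ/2}\cup a^*\nu^{\BZ/2}$, one form is symmetric and the other is alternating.

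Let $L_M$ be the group of graded isometries. Let $\FX_M$ be the space of skew-adjoint operators $x$ with $xM_a\subset M_{a\nu}$. This is the Vogan variety. Its $L_M$-orbits are the L-parameters with infinitesimal parameter $\lambda_M$. Its simple equivariant perverse sheaves $\IC(\pi)$ correspond to the members $\pi$ of their packets. Put $\FX=\FX_M\times\FX_N$ and $L=L_M\times L_N$, and define
\[
\sS=\bigoplus_a\Hom(M_a,N_{a\nu^{-1/2}}),\qquad \Phi(x,v)=\mathrm{tr}\big(v^*(x_Nv-vx_M)\big),\quad x\in\FX,\ v\in\sS .
\]
The radical of the quadratic form $\Phi(x,\cdot)$ is $K_x=\{v: x_Nv=vx_M\}$. Its dimension is $d(M,N)$, where $(M,N)$ is the parameter given by $x$.

We use $\ell$-adic sheaves over the algebraic closure of a large finite field of large characteristic, and identify $\overline{\mathbb{Q}}_\ell$ with $\BC$. The simple equivariant perverse sheaves and their Ext algebras are then the same as over $\BC$, by \cite[\S6]{BBD}. Let $\CE(\Phi)$ be the pullback of an Artin-Schreier sheaf. Let $\kappa$ be the character \eqref{eta} of $L$ for the parameter $x=0$. With $p:\FX\times\sS\to\FX$ the projection, the \emph{Gauss sheaf} is
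\[
\CG=\kappa\otimes p_!\,\CE(\Phi).
\]

\begin{lem} \label{stalk}
The stalk $\CG_x$ is a line in degree $\dim\sS+\dim K_x$, and is pure of that weight. The stabilizer of $x$ acts on it by $\kappa\cdot\det(\,\cdot\mid\sS/K_x)=\eta_{M,N}$.
\end{lem}

\begin{proof}
Everything but the last equality is the evaluation of a quadratic Gauss sum. Let $R$ be a conjugate self-dual Weil-Deligne representation with monodromy $x$. The ratio of $\epsilon(R)$ to the same factor for $x=0$ is
\[
\det\big(-q_E^{-1/2}\mathrm{Frob}\mid R^{I}/\ker x\big).
\]
Let $r_z$ be the rank of $x$ on the $\nu^z$-isotypic part. Duality gives $r_z=r_{-1-z}$, and the contributions of $z$ and $-1-z$ cancel when these characters are distinct. Of the two remaining characters, $\nu^{-1/2}$ contributes $(-1)^{r_{-1/2}}$ and its quadratic twist contributes $1$. For $R=M^g\otimes N^\vee$, the number $r_{-1/2}$ is the dimension of the $(-1)$-eigenspace of $g$ on $\sS/K_x$. The same argument applies to $g'$.
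\end{proof}

\section{Hecke algebras and Mackey families} \label{sec-H}

\subsection{Hecke algebras}
This subsection recalls known results. Fix a supercuspidal representation $\pi_c$ with infinitesimal parameter $\lambda_c$. For $\rho=\rho^*$, let $\alpha(\rho)\geq0$ be the point at which $\rho\nu^\alpha\rtimes\pi_c$ is reducible. Consider all sequences $\chi=(a_1,\ldots,a_n)$ in $\CI$ with $\lambda_M=\lambda_c+\sum_i(a_i+a_i^*)$. The group $\FW$ of signed permutations acts transitively on them, a sign change acting by $a\mapsto a^*$. It also acts on
\[
\CK=\bigoplus_\chi\mathrm{Frac}(\CA)\,e_\chi,\qquad \CA=\BC[[t_1,\ldots,t_n]].
\]
Its simple reflections $s_1,\ldots,s_n$ have roots $\beta=t_1-t_2,\ldots,t_{n-1}-t_n,t_n$. Let $\BH\subset\CK\rtimes\FW$ be generated by the $\CA e_\chi$ and by the following elements, one for each simple reflection $s$ and each $\chi$:
\[
T_se_\chi=\begin{cases}
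\beta^{-1}(1-s)e_\chi, & \text{if $s\chi=\chi$, unless $s=s_n$ and $\alpha(a_n)=0$},\\
\beta s\,e_\chi, & \text{if $s=s_i$, $i<n$, $a_i=a_{i+1}\nu$, or if $s=s_n$, $a_n=\rho\nu^{\alpha(\rho)}$, $\alpha(\rho)>0$},\\
s\,e_\chi, & \text{otherwise}.
\end{cases}
\]
This is a completed affine Hecke algebra in the form given by \cite{L1}. It has finite global dimension, and it preserves $\bigoplus_\chi\CA e_\chi\subset\CK$.

On the $p$-adic side, let $P_\chi=a_1\nu^{t_1}\times\cdots\times a_n\nu^{t_n}\rtimes\pi_c$, a representation over $\CA$. It is a completion of one of Bernstein's projective generators. For the second group we induce from $a_i^c\mu$ in place of $a_i$, so that the entries of $\chi$ refer to $N$.

On the geometric side, let $\Lambda\subset M_{a^*}$ be an isotropic line with stabilizer $P$, and put $M'=\Lambda^\perp/\Lambda$. Consider
\[
[\FX_{M'}/\BG_m\times L_{M'}]\xleftarrow{\ f\ }[\{x: x\Lambda=0\}/P]\xrightarrow{\ g\ }[\FX_M/L_M].
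\]
Put $\Ind_a=g_*f^*$ and $\Res_a=f_!\,g^*$. In what follows we ignore even shifts accompanied by the matching Tate twist, and then $\Res_a$ is left adjoint to $\Ind_a$. Let $\CC$ be the cuspidal local system of $\pi_c$, extended by zero. It is clean, and all $\Res_a\CC$ vanish. Put $\CL_\chi=\Ind_{a_1}\cdots\Ind_{a_n}\CC$ and $\CL=\bigoplus_\chi\CL_\chi$. The Chern classes $t_i$ of the $n$ lines act on $\CL_\chi$. Let $\BD$ be Verdier duality.

\begin{thm}[{\cite{He,L1,L2}, \cite[Theorems B--D]{AMS}, \cite[Theorems A, B, E]{So}}] \label{KL}
The algebra $\BH$ is isomorphic to the completed endomorphism algebra of $\bigoplus_\chi P_\chi$, and to the completion of $\Ext^*_{L_M}(\BD\CL,\BD\CL)$. The isomorphisms respect the $e_\chi$, the $t_i$ and parabolic induction. The complex $\CL$ is semisimple. Its simple summands are the $\IC(\pi)$ for $\pi$ with the given cuspidal support, and $\IC(\pi)$ corresponds to the summand of $\bigoplus_\chi P_\chi$ with irreducible quotient $\pi$.
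\end{thm}

We also need the Mackey formula. The complex $\Res_b\CL_\chi$ has a finite filtration with one quotient $\CL_{\chi\setminus j}$ for each pair $(j,\pm)$ such that $a_j^\pm=b$. On this quotient $t_j$ acts as $\pm$ the Chern class of $\Lambda$. To see this, stratify by the step of the self-dual flag in which $\Lambda$ first appears. A one-dimensional step gives an affine fibration over the stack defining $\CL_{\chi\setminus j}$. The middle step contributes zero, because $\Res_b\CC=0$.

By adjunction and induction, $\Ext^j(\CL,\CL)$ vanishes for odd $j$ and is pure of weight $j$. In particular the filtration splits. The same induction shows that there are no extensions between different cuspidal supports, so the equivariant derived category is the direct sum of the corresponding subcategories.

\subsection{Mackey families}
Fix supercuspidal representations $\pi_c,\sigma_c$ for the two towers. From now on $\chi=(a_1,\ldots,a_n;b_1,\ldots,b_m)$, with variables $t_i,t_j'$. The symbols $\CA,\FW,\CK,\BH_\lambda$ refer to the product of the two groups. Let $e_a$ be the sum of the $e_\chi$ with $a_1=a$, and $e'_b$ the sum of those with $b_1=b$. Write $\lambda-a$ for $(\lambda_M-a-a^*,\lambda_N)$.

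\begin{defn}
A Mackey family is a collection of $\BH_\lambda$-modules $\CM_\lambda$, of dimension at most one when $n=m=0$, which has the following properties and those obtained by exchanging the two groups.
\begin{enumerate}
\item[(M1)] For each $a$ there is an exact sequence of $\BH_{\lambda-a}[[t_1]]$-modules
\[
0\to\CM_{\lambda-a}[[t_1]]\to e_a\CM_\lambda\to Q_a\to0 .
\]
The module $Q_a$ is generated by $e'_{a\nu^{1/2}}Q_a$ over the algebra of the second group. Each $e_\chi Q_a$ has a filtration with one quotient for each $(j,\pm)$ such that $b_j^\pm=a\nu^{1/2}$. This quotient is $e_{\chi'}\CM_{\lambda'}[[t_1]]$, where $\chi'$ omits $a_1$ and $b_j$, and $t_j'$ acts on it as $\pm t_1$.
\item[(M2)] If $m=0$, $\chi=(a,a\nu,\ldots)$ and $s=s_1$, then $e_{s\chi}\CM_\lambda=Je_\chi\CM_\lambda$ for some $J\in e_{s\chi}\BH_\lambda e_\chi$ which satisfies $Jf=s(f)J$ for all $f\in\CA$.
\end{enumerate}
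\end{defn}

\begin{prop} \label{rigid}
If two Mackey families have the same tempered simple quotients whenever $n+m\leq1$, then their members are isomorphic for every $\lambda$.
\end{prop}

\begin{proof}
If the member with $n=m=0$ vanishes, then all members vanish by (M1). Assume that it has dimension one.

\emph{Step 1: each $e_\chi\CM_\lambda$ is torsion free of rank one over $\CA$.} By (M1) and induction it is finitely generated of rank one, and its nonzero associated primes have the form $(t_i\mp t_j')$. These primes contain no root. Once the roots are inverted, $\BH_\lambda$ contains $\FW$. Hence $\FW$ permutes the associated primes of the various $e_\chi\CM_\lambda$. Choose $\chi$ so that $a_1$ or $b_1$ has the largest exponent among all $a_i^\pm,b_j^\pm$. The corresponding quotient in (M1) vanishes, so this $e_\chi\CM_\lambda$ is torsion free. Therefore all of them are.

\emph{Step 2: the reflexive hulls agree.} By Galois descent we may embed $\CM_\lambda$ in $\CK$. Its reflexive hull $\bigoplus_\chi\CA h_\chi e_\chi$ is stable under $\BH_\lambda$. Let $s$ be a simple reflection with root $\beta$. Since $s\in\BH_\lambda[\beta^{-1}]$, the divisor of $s(h_\chi)/h_{s\chi}$ is supported on $\beta=0$. If $s\chi\neq\chi$, let $o(s,\chi)$ be its multiplicity. If $s\chi=\chi$, let $o(s,\chi)$ be the parity of the order of $h_\chi$ along $\beta=0$.

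These numbers do not depend on the embedding. They are unchanged by passing to the submodule in (M1), because $Q_a$ is supported on hyperplanes $t_1=\pm t_j'$. To compute them we may therefore assume, by symmetry, that $m=0$ and $s=s_1$. Then each $e_\chi\CM_\lambda$ is free. There are four cases.
\begin{itemize}
\item If $s\chi\neq\chi$ and $T_s=s$ on both $e_\chi$ and $e_{s\chi}$, then $o=0$.
\item If $T_se_\chi$ is a divided difference, stability under it forces $o$ to be even.
\item Suppose that $\chi=(a,a\nu,\ldots)$, up to replacing $\chi$ by $s\chi$. The element $J$ of (M2) equals $fs$ with $f\in\CA$, so $fs(h_\chi)$ generates $\CA h_{s\chi}$. Also $s(h_\chi)\in\CA h_{s\chi}$, since $se_\chi\in\BH_\lambda$. Hence $o=0$.
\item Otherwise $n=1$ and $a_1=\rho\nu^{\pm\alpha(\rho)}$. There are two lattices up to scaling. Each has one simple quotient, these quotients are distinct, and at least one of them is tempered. So $o$ is determined by the tempered simple quotients.
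\end{itemize}
Thus $o$ is the same for the two families. If $h'_\chi$ belongs to the second family, the divisor of $(h_\chi/h'_\chi)_\chi$ is $\FW$-invariant. It has even multiplicity along each reflecting hyperplane of the stabilizer $\FW_\chi$. The group $\FW_\chi$ is generated by reflections, so $\CA^{\FW_\chi}$ is a power series ring. The divisor is therefore that of an element of $\CK^\FW$. After rescaling, $h_\chi=h'_\chi$ for all $\chi$.

\emph{Step 3: the generators agree.} Shuffle the $a_i$ with the $b_j$, and apply the injections of (M1) in the resulting order. This gives a free submodule $\CA g\subset e_\chi\CM_\lambda$. By (M1) and Step 1, the length of $e_\chi\CM_\lambda/\CA g$ at each prime of height one depends only on $\chi$ and the shuffle. Hence $\CA g$ is the same submodule of $\CK$ for both families.

It remains to show that these submodules generate $\CM_\lambda$. Let $C$ be the quotient by the submodule they generate. By induction, $e_aC$ is a quotient of $Q_a$. So $e_aC\neq0$ implies $e'_{a\nu^{1/2}}C\neq0$, and likewise with the two groups exchanged. Only finitely many exponents occur, so $C=0$.
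\end{proof}

\section{A geometric test for distinction} \label{sec-test}

\subsection{The $p$-adic family}
Let $\CF(\pi,\sigma)$ be the complex of derived $H$-coinvariants of $\pi\otimes\sigma\otimes\xi^\vee$. All representations below are supported on finitely many Bernstein components.

\begin{lem} \label{mackey}
Let $\tau$ be a smooth representation of $\GL_k(E)$, with Bernstein-Zelevinsky derivatives $\tau^{(j)}$. Then $\CF(\tau\rtimes\pi,\sigma)$ has a natural filtration whose graded pieces, from the subobject $j=k$ to the quotient $j=0$, are
\[
\CF\big(\pi,\ (\tau^{(j)}\nu^{1/2}\mu^{-1}\otimes\Jac_{k-j}\,\sigma)_{\GL_{k-j}(E)}\big),
\]
the coinvariants being derived.
\end{lem}

\begin{proof}
Call the pair basic if the space of $\tau\rtimes\pi$ exceeds that of $\sigma$ by a line (Bessel case), or is equal to it (Fourier-Jacobi case). For basic pairs we use the orbit analysis of \cite[\S\S15--16]{GGP1} and \cite[\S1]{MW}.

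In the Bessel case, $G'$ has at most two orbits on the isotropic subspaces $X$ of dimension $k$, according as $X\subset V'$ or not. In the Fourier-Jacobi case, the mixed model of the Weil representation is filtered by the two orbits of $\GL(X)$ on $X^*$. In both cases the closed orbit gives $\tau\nu^{1/2}\mu^{-1}\rtimes(\pi\otimes\xi^\vee)$. The open orbit gives a representation compactly induced from the restriction of $\tau$ to the mirabolic subgroup. Its Bernstein-Zelevinsky filtration has quotients
\[
\tau^{(j)}\nu^{1/2}\mu^{-1}\rtimes\mathrm{ind}(\pi\otimes\xi^\vee),\qquad 1\leq j\leq k .
\]
Here $\mathrm{ind}$ is compact induction from the Bessel or Fourier-Jacobi subgroup of the pair in which $\pi$ is the smaller member. Frobenius reciprocity gives the lemma for basic pairs.

Now choose characters $\omega_i$ of $E^\times$ in new inertial classes, so that every graded piece in which one of them survives is zero. The basic case shows that $\CF(\omega_1\times\cdots\times\omega_r\rtimes\pi,\sigma)=\CF(\pi,\sigma)$ whenever the pair on the left is basic. It follows that $\CF$ is unchanged when one such character is added to the smaller member of any pair. The same holds for the larger member, since we may first enlarge the other one. For a general pair, add characters to both members until the pair is basic, apply the basic case, and remove the characters again.
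\end{proof}

Let $\CM^{\rm rep}_\lambda$ be the completion of $\bigoplus_\chi H_0\,\CF(P_{a_1,\ldots,a_n},P_{b_1,\ldots,b_m})$. By right exactness, $m(\pi,\sigma)$ is the multiplicity of the simple module of $\pi\boxtimes\sigma$ in the cosocle of $\CM^{\rm rep}_\lambda$.

\begin{lem}
The modules $\CM^{\rm rep}_\lambda$ form a Mackey family.
\end{lem}

\begin{proof}
We apply Lemma \ref{mackey} to Bernstein's projective generators, and then complete, which is exact. Jacquet functors and restriction to closed subgroups preserve projectivity, so no higher homology occurs.

Take $\tau=a\nu^{t_1}$. Only $j=k$ and $j=0$ contribute, and this gives the sequence in (M1). The geometric lemma for $\Jac_k P_{b_1,\ldots,b_m}$ gives the filtration of $Q_a$. If the piece $j=0$ is nonzero for an irreducible $\sigma$, then $\sigma$ embeds in some $a^\vee\nu^{-1/2}\mu\rtimes\sigma_1$. It is then a quotient of some $a^c\nu^{1/2}\mu\rtimes\sigma_2$. By Nakayama's lemma, $e'_{a\nu^{1/2}}Q_a$ generates $Q_a$.

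For (M2), let $J$ be the standard intertwining operator $a\nu^{t_1}\times a\nu^{1+t_2}\to a\nu^{1+t_2}\times a\nu^{t_1}$. At $t_1=t_2=0$ its image is the generic constituent, so it induces an isomorphism of top derivatives. When $\sigma$ is supercuspidal, only the top derivative contributes in Lemma \ref{mackey}.
\end{proof}

\subsection{The geometric family}
For equivariant complexes $A$ on $\FX_M$ and $B$ on $\FX_N$, put
\[
\CF^{\rm geo}(A,B)=\Ext_L^*(\CG,\BD(A\boxtimes B)).
\]
This is the graded dual of $H_c^*([\FX\times\sS/L],(A\boxtimes B)\otimes\kappa\otimes\CE(\Phi))$. Let $\CM^{\rm geo}_\lambda$ be the completion of $\CF^{\rm geo}(\CL,\CL')$, where $\CL'$ is the complex of the second group.

\begin{lem} \label{geo}
The modules $\CM^{\rm geo}_\lambda$ form a Mackey family. The part of $\CF^{\rm geo}(\CL,\CL')$ in degree $j$ is pure of weight $j$.
\end{lem}

\begin{proof}
For $n=m=0$ this follows from Lemma \ref{stalk} and cleanness.

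Let $u$ span an isotropic line in $M_{a^*}$, and write $M=\langle u\rangle\oplus M'\oplus\langle u^\vee\rangle$. By base change, $\CF^{\rm geo}(\Ind_aA,B)$ is computed on the triples $(x_M,x_N,v)$ with $x_Mu=0$, modulo $\BG_m\times L_{M'}\times L_N$. The character $\kappa$ restricts to the character of the smaller pair. The function $\Phi$ is linear in the components of $x_M$ outside $\FX_{M'}$, and integrating over them imposes $v^*vu=0$. We divide what remains into two parts.

On the closed part $vu=0$, the function $\Phi$ does not involve $v(u^\vee)$ and equals the function of $(M',N)$. This part contributes $\CF^{\rm geo}(A,B)[t_1]$.

On the open part, $w=vu$ is a nonzero isotropic vector of degree $(a\nu^{1/2})^*$, and the image of $v$ lies in $w^\perp$. Such vectors form one orbit. The stabilizer of $w$ is the parabolic subgroup of $L_N$ fixing $\langle w\rangle$, with $\BG_m$ acting in the same way on $u$ and $w$. The vector $v(u^\vee)$ is now unconstrained. It enters $\Phi$ through a nonzero multiple of $\langle x_Nw,v(u^\vee)\rangle$, so integrating over it imposes $x_Nw=0$. After this, $\Phi$ is the function of $(M',w^\perp/w)$, and does not involve the $w$-component of $v|_{M'}$. So the open part contributes $\CF^{\rm geo}(A,\Res_{a\nu^{1/2}}B)$.

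We obtain a long exact sequence, natural in $A$ and $B$. Take these to be of the form $\CL_\chi$. By the Mackey formula and induction, all terms lie in degrees of one parity and are pure. The sequence therefore breaks into the short exact sequences of (M1), with the required filtration. The unit $B\to\Ind\,\Res\,B$ becomes split injective after applying $\Res$. Also, $\Ind\,\Res\,B$ is a sum of shifts of complexes whose sequence starts with $a\nu^{1/2}$. This gives the generation property of $Q_a$.

Let $\chi=(a,a\nu,\ldots)$ and $s=s_1$. Both $\CL_\chi$ and $\CL_{s\chi}$ are direct images from stacks parametrizing an $x$-stable isotropic plane $F_2$. The second stack is the divisor $x|_{F_2}=0$ in the first. Let $J$ be induced by the Gysin map; it commutes with the Chern classes of the two lines. When $m=0$, both modules come entirely from the closed part $v(F_2)=0$. There the integrand does not involve the coordinate $x|_{F_2}$, so $J$ is an isomorphism. This proves (M2).
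\end{proof}

\subsection{The local criterion}
Let $x\in\FX$, and let $\Sigma_M,\Sigma_N$ be transversal slices to the orbits of $x_M,x_N$. Let $\Sigma$ be one of $\Sigma_M\times\Sigma_N$, $\Sigma_M\times\{x_N\}$ and $\{x_M\}\times\Sigma_N$. We say that $\CG$ is \emph{visible} along $\Sigma$ if the restriction map
\[
c:\CG|_\Sigma\to\delta_x\otimes\CG_x
\]
is nonzero on perverse cohomology near $x$.

\begin{prop} \label{weights}
Let $S=\IC(O,\eta)$ be a simple equivariant perverse sheaf on $\FX$, and let $x\in O$. Let $m(S)$ be the multiplicity of its simple module in the cosocle of $\CM^{\rm geo}_\lambda$.
\begin{enumerate}
\item $m(S)$ is the multiplicity of $S$ in $\bigoplus_j\mathrm{gr}^W_j\,\pH^j(\CG)$.
\item If $m(S)\neq0$, then $\eta=\eta_{M,N}$ and $\CG$ is visible along $\Sigma_M\times\Sigma_N$.
\item If $\eta=\eta_{M,N}$ and $\CG$ is visible along $\Sigma_M\times\{x_N\}$ and $\{x_M\}\times\Sigma_N$, then $m(S)\neq0$.
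\end{enumerate}
\end{prop}

\begin{proof}
Work in the summand of the derived category that contains $S$, and let $D_0$ be the component of $\CG$ there. Write $\mathsf{E}(D)=\Ext^*_L(D,\BD(\CL\boxtimes\CL'))$. Construct triangles
\[
D_i\to C_i\to D_{i+1}\to
\]
in which $C_i$ is semisimple and $\mathsf{E}(C_i)\to\mathsf{E}(D_i)$ is a graded projective cover. Then $\mathsf{E}(D_{i+1})$ is its kernel. Since the global dimension is finite, $D_i=0$ for large $i$. The shifts of $S$ occur $m(S)$ times in $C_0$.

By the uniqueness of projective covers, the Frobenius structure of $D_0$ induces structures on all $C_i$ and $D_i$, compatible with the triangles. Lemma \ref{geo} and the purity of the Ext algebra show inductively that each $\mathsf{E}(C_i)$ is pure. So the multiplicity spaces of $C_i$ have the weights of a pure complex of weight zero.

Let $m^j(D)=\Hom(P_S,\pH^jD)$, where $P_S$ is the projective cover of $S$ among equivariant perverse sheaves. Then $m^j(C_i)$ is pure of weight $j$. By descending induction on $i$, the weights of $m^j(D_i)$ are at most $j$, and the kernel of $m^j(D_i)\to m^j(C_i)$ has weights at most $j-1$. The composite $m^j(C_0)\to m^j(D_1)\to m^j(C_1)$ vanishes by minimality, so its first arrow vanishes by weights. Thus $m^j(C_0)$ is the quotient of $m^j(D_0)$ of weight $j$. This proves (1).

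If $m(S)\neq0$, we have found a map from $\CG$ to a shift of $S$ which is nonzero on perverse cohomology. It remains so on $\Sigma_M\times\Sigma_N$, where $S$ becomes $\delta_x\otimes\eta$. By adjunction it is a multiple of $c$ there, and Lemma \ref{stalk} gives (2).

For (3), let $\iota:O\to\FX$ be the inclusion and $d$ the degree of $\CG_x$. The space $\Ext^{-d}_L(D_0,\iota_*\eta)$ is a line of weight $-d$, spanned by a map $\tilde c$ which induces $c$. The weights of $\Ext^j(C_i,\iota_*\eta)$ are at least $j$. By descending induction the same holds for $\Ext^j(D_i,\iota_*\eta)$. So the image of $\tilde c$ in $\Ext^{1-d}(D_1,\iota_*\eta)$ is zero, and $\tilde c$ factors through $C_0$. As it spans a line, it factors through a single summand $(S_1\boxtimes S_2)[k]$ of $C_0$.

Suppose that the support of $S_1$ is larger than the closure of the orbit of $x_M$. Then the restriction of this summand to $\Sigma_M\times\{x_N\}$ is a semisimple complex with no summand supported at $x$. Hence $c$ vanishes on perverse cohomology there, contrary to the hypothesis. The same applies to $S_2$. So $S_1\boxtimes S_2$ has support $\overline O$, and it equals $S$.
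\end{proof}

\begin{thm} \label{test}
For all irreducible $\pi,\sigma$ we have $m(\pi,\sigma)=m(\IC(\pi)\boxtimes\IC(\sigma))$.
\end{thm}

\begin{proof}
We apply Proposition \ref{rigid} to $\CM^{\rm rep}$ and $\CM^{\rm geo}$. A tempered parameter has an open orbit. By Proposition \ref{weights}, a tempered simple module is therefore a quotient of $\CM^{\rm geo}_\lambda$ exactly when its label is $\eta_{M,N}$. By Theorem \ref{temp} the same is true for $\CM^{\rm rep}_\lambda$. For the smaller groups in the two towers, we apply that theorem after inducing to $G\times G'$ from unitary characters $\omega\neq\omega^*$ in new inertial classes. This changes neither the multiplicity, nor the label, nor \eqref{eta}.
\end{proof}

The next lemma decides visibility in the cases we need. Put $\CZ=\{(y,v): y\in\Sigma,\ v\in K_y\}$.

\begin{lem} \label{visible}
\begin{enumerate}
\item If $\dim K_y$ is constant on a curve through $x$ in $\Sigma$, then $\CG$ is not visible along $\Sigma$.
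\item If $\{x\}\times K_x$ is an irreducible component of $\CZ$, then $\CG$ is visible along $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\gamma$ be the normalization of the curve, and $d$ the degree of $\CG_x$. Then $\gamma^*\CG$ is a lisse sheaf placed in degree $d$. So $\gamma_*\gamma^*\CG$ lies in perverse degree $d+1$. The map $c$ factors through it, and its target lies in perverse degree $d$.

(2) Near $x$, the form $\Phi$ is nondegenerate on a complement of $K_x$. Completing the square, we may replace $\Phi$ by a family of forms $q_y$ on $K_x$ with $q_x=0$. This only tensors $\CG$ with a shifted lisse sheaf of rank one. Choose $v_0\in K_x$ such that $(x,v_0)$ lies on no other component of $\CZ$. Then $q_y(v_0,\cdot)=0$ only for $y=x$, near $x$.

On $\Sigma\times\mathbb{A}^1$, with coordinates $(y,\varepsilon)$, let $\widetilde\CG$ be the direct image with proper supports, along $u\in K_x$, of
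\[
\CE\big(2q_y(v_0,u)+\varepsilon^2q_y(u,u)\big).
\]
For $\varepsilon\neq0$, the substitution $v=v_0/\varepsilon+\varepsilon u$ identifies $\widetilde\CG$ with $\CG\otimes\CE(-q_y(v_0,v_0)/\varepsilon^2)$. The twist is trivial along $y=x$. Suppose that $c$ vanishes on perverse cohomology. Nearby cycles are t-exact, so the induced map $R\Psi\widetilde\CG\to\delta_x\otimes\CG_x$ also vanishes on perverse cohomology. But $\widetilde\CG|_{\varepsilon=0}$ is supported at $x$, and the composite
\[
\widetilde\CG|_{\varepsilon=0}\to R\Psi\widetilde\CG\to\delta_x\otimes\CG_x
\]
is an isomorphism. This is a contradiction.
\end{proof}

\section{Multiplicity formula for non-crossing parameters} \label{sec-nc}

\subsection{Control}
Fix a line of good parity for $M$. Its shift by $\nu^{1/2}$ has good parity for $N$, and we draw the arcs and points of both parameters on one real axis. The word \emph{inside} always means strictly inside.

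Let $s=(i,j)$ be an arc of $M$. Its \emph{children} are the maximal arcs and points of $M$ inside it, counted with multiplicity. A child is \emph{active} if its right end is at least $-i-1$; this says that it is linked to $\rho[-i,j]$. A child is \emph{shielded} if it is inside an arc of $N$ which is itself inside $s$. Let $t_1\leq\cdots\leq t_r$ be the active, unshielded children that are points. They divide $s$ into open intervals
\[
J_0=(i,t_1),\quad J_1=(t_1,t_2),\quad\ldots,\quad J_r=(t_r,j),
\]
with $J_0=(i,j)$ if $r=0$.

\begin{defn} \label{control}
Let $M$ be non-crossing. We say that $N$ controls $M$ if the following hold for every arc $s=(i,j)$ of $M$.
\begin{enumerate}
\item[(C1)] Every active child which is an arc is shielded.
\item[(C2)] Each of $J_1,\ldots,J_r$ contains an arc or a point of $N$. So does $J_0$, if $i\geq-\half$.
\end{enumerate}
\end{defn}

When $i\geq-\half$, every child is active.

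\begin{prop} \label{oneside}
Let $M$ be non-crossing and $N$ arbitrary, and let $\Sigma=\Sigma_M\times\{x_N\}$. If $N$ controls $M$, then $\{x\}\times K_x$ is an irreducible component of $\CZ$. Otherwise $\dim K_y$ is constant on a curve through $x$ in $\Sigma$.
\end{prop}

\subsection{Equations on the slice}
Write the segment $\rho[-i,j]$ as the ordered pair $p=(i_p,j_p)=(i,j)$. Its dual is $\bar p=(j,i)$. Write $p<p'$ if $i_p>i_{p'}$ and $j_p<j_{p'}$. Write $p\prec p'$ if moreover $j_p\geq-i_{p'}-1$, which means that the two segments are linked. Choose a basis $e_{p,k}$, $-i_p\leq k\leq j_p$, of each summand of $M$, with $x_Me_{p,k}=e_{p,k+1}$. We may assume that the form pairs $e_{p,k}$ with $\pm e_{\bar p,-k}$.

For $p\prec p'$, let $X_{p',p}$ send $e_{p,j_p}$ to $e_{p',j_p+1}$ and kill the other basis vectors. These operators form a basis of $\Ext^1(M,M)$. The operator $-X_{p',p}^*$ sends $e_{\bar p',-j_p-1}$ to $\pm e_{\bar p,-j_p}$, and its class is $\pm X_{\bar p,\bar p'}$. When $p=\bar p'$ the sign is $+$. Indeed, on a line of good parity $p\oplus p'$ deforms to the sum of its two self-dual segments.

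Since $M$ is non-crossing, every linked pair is, up to duality, a pair $p\prec s$ in which $s$ is an arc, and either $p=\bar s$ or both ends of $p$ are inside $s$. We may therefore take for $\Sigma_M$ the space of operators
\[
y=x_M+\sum_{p\prec s}y_{s,p}\,(X_{s,p}-X_{s,p}^*),
\]
summed over these pairs. The coordinate $y_{s,\bar s}$ exists exactly when $i_s\geq-\half$. We set it equal to zero otherwise.

The space $K_y$ is the direct sum, over the segments $z$ of $N$, of the spaces of morphisms $(M,y)\to z$ of degree $-\half$. Such a morphism is the same as a linear form on $M_{j_z+1/2}$ which vanishes on the image of
\[
y^{\,i_z+j_z+1}:M_{-i_z-1/2}\to M_{j_z+1/2}.
\]
The segments of $M$ which contain both degrees give an invertible block of this matrix. Let $R_z(y)$ be its Schur complement. The rows of $R_z$ are the segments $p'>z$ that contain the target degree. Its columns are the segments $p<z$ that contain the source degree. Thus
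\begin{equation} \label{Zeq}
\CZ=\{(y,(\varphi_z)_z): \varphi_zR_z(y)=0\text{ for all }z\},\qquad R_z(x_M)=0 .
\end{equation}
If $p\prec p'$ and $p<z<p'$, then the row $p'$ and the column $p$ both exist.

The operator $y$ is triangular for the order $<$. So each monomial in the entry $R_z(p',p)$ corresponds to a chain $p\prec\cdots\prec p'$. The linear term of $R_z(s,p)$ is $y_{s,p}$ for $p\neq\bar s$, and is $2y_{s,\bar s}$ for $p=\bar s$.

Consider a chain $\bar s\prec t\prec s$ through a point $t$. A path along it must leave $\bar s$ in degree $-t-1$, cross the whole of $t$, and enter $s$ in degree $t+1$. This is possible exactly when $i_z,j_z>t$. There is no further term from the Schur complement. Such a term requires $t$ to contain both degrees, and then the source degree is already larger than $-t-1$. Suppose now that the only nonzero coordinates involving $s$ or segments inside it are $y_{s,\bar s}$ and the $y_{s,t_k}$. If both ends of $z$ lie in $J_h$, we obtain
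\begin{equation} \label{quadric}
R_z(s,\bar s)=2y_{s,\bar s}+\sum_{k\leq h}\epsilon_k\,y_{s,t_k}^2
\end{equation}
whenever this entry exists. The signs $\epsilon_k$ do not depend on $z$. The entry exists if $h\geq1$, and also if $i_s\geq-\half$.

\subsection{Proof of Proposition \ref{oneside}}
Suppose that (C1) fails for a child $p$ of $s$. Let $y_{s,p}$ be the only nonzero coordinate. The only chains are then $p\prec s$ and $\bar s\prec\bar p$. They can contribute to $R_z$ only if $z$ or $\bar z$ is an arc that shields $p$. So all $R_z$ vanish on this line, and $\dim K_y$ is constant on it.

Suppose that (C2) fails for $J_g$. There are $y_{s,\bar s}$ and $y_{s,t_k}$, not all zero, for which the right side of \eqref{quadric} vanishes for every $h\neq g$. For $0<g<r$, take $\epsilon_gy_{s,t_g}^2+\epsilon_{g+1}y_{s,t_{g+1}}^2=0$. For $g=r\geq1$, let only $y_{s,t_r}$ be nonzero. For $g=0$, take $y_{s,\bar s}\neq0$, with $2y_{s,\bar s}+\epsilon_1y_{s,t_1}^2=0$ if $r\geq1$. Scaling gives a curve of such solutions, on which we set all other coordinates equal to zero.

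The entries $R_z(s,t_k)$ and $R_z(t_k,\bar s)$ do not exist, because $t_k$ is unshielded. If $R_z(s,\bar s)$ exists, then both ends of $z$ are inside $s$. Since no $t_k$ is shielded, they lie in one interval $J_h$, and $h\neq g$ by assumption. So again all $R_z$ vanish on the curve.

Now suppose that $N$ controls $M$. For each arc or point $z$ of $N$ that is inside some arc of $M$, let $s(z)$ be the smallest such arc. Let $\varphi_z$ be the basis vector of the row $s(z)$, if this row exists. Let all other $\varphi_z$ be zero. We claim that the equations $\varphi_zR_z(y)=0$ force $y=x_M$. We prove by induction that all coordinates $y_{s,p}$ vanish, assuming this for the arcs inside $s$.

Let $p\prec s$ have both ends inside $s$, and suppose that $p$ is not one of the $t_k$. The child of $s$ that contains or equals $p$ is active. It is shielded, by (C1) or by the definition of the $t_k$. Let $z$ be an arc that shields it. Then $s(z)=s$ and $p<z<s$. Every chain from $p$ to $s$ stays inside $s$ until its last step. By the induction hypothesis $R_z(s,p)=y_{s,p}$, so this coordinate vanishes.

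Only $y_{s,\bar s}$ and the $y_{s,t_k}$ remain. Each interval $J_h$ named in (C2) contains an arc or point $z$ of $N$. If $z$ is inside a child of $s$, that child is active, and we replace $z$ by an arc that shields it. This arc lies in the same interval $J_h$. So we may assume that $s(z)=s$. Hence \eqref{quadric} vanishes for $1\leq h\leq r$. We also have $y_{s,\bar s}=0$, by the case $h=0$ or by convention. Subtracting consecutive equations gives $y_{s,t_k}^2=0$ for all $k$. This proves the claim.

We have found a point $(x,\varphi)$ at which the projection $(y,\varphi)\mapsto\varphi$ from \eqref{Zeq} to $K_x$ has a zero-dimensional fibre. So $\CZ$ has dimension at most $\dim K_x$ at that point, and $\{x\}\times K_x$ is an irreducible component. \qed

\subsection{Proof of Theorem \ref{law}}
Assume (1). By Theorem \ref{test} and Proposition \ref{weights}(2), the root number condition holds and $\CG$ is visible along $\Sigma_M\times\Sigma_N$. Given a generization $(M',N')$, choose a curve through $x$ in this slice whose generic point lies in the orbit of $(M',N')$. Semicontinuity gives $d(M',N')\leq d(M,N)$, and Lemma \ref{visible}(1) excludes equality. So (2) holds.

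Now let $M$ and $N$ be non-crossing. Near $x$, the slice meets the orbit of $x$ only in $x$. Hence the generic point of a curve as in Proposition \ref{oneside} is a generization with the same value of $d$. Applying this to both parameters shows that (2) implies (3).

Finally assume (3). By Proposition \ref{oneside} and Lemma \ref{visible}(2), the sheaf $\CG$ is visible along both partial slices. Proposition \ref{weights}(3) and Theorem \ref{test} give (1). \qed

\begin{rmk} \label{examples}
Let $\tau$ be a distinguished supercuspidal representation of $\GL_k(E)$. Let $\pi_\tau$ be the Langlands quotient of $\tau\nu^{1/2}\rtimes1$, as in \cite{ST,LMS}. Its parameter is the single arc $(-\half,\half)$. By Theorem \ref{law}, a tempered $\sigma$ is a quotient of a Fourier-Jacobi descent of $\pi_\tau$ exactly when $\phi_\sigma$ contains $\tau\mu^{-1}$ and $(\pi_\tau,\sigma^\vee)$ satisfies the root number condition. This agrees with those papers.

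Now take two copies of this arc, which is a crossing parameter. Let $N$ be tempered, with a single point $0$ and nothing else on the shifted line. Then $d$ drops under every generization. However, $\CG$ is the Fourier transform of a complex supported on the symmetric $2\times2$ matrices of rank at most one. So $\delta_0$ is not a constituent of $\CG$, and the multiplicity is zero.
\end{rmk}

\section{Two families of Arthur packets} \label{sec-A}

\subsection{Regular packets}
In \eqref{member}, a block $\sB$ consists of the nested arcs $(B+k,A-k)$ for $0\leq k<l$, and the points $B+l,\ldots,A-l$. Since $B\geq0$, all children are active. Each position is occupied at most once in each parameter.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $l$ on all blocks of both parameters. This determines $(M,N)$. By Theorem \ref{law}, only the pair labelled by $\eta_{M,N}$ can be distinguished. We must decide when it belongs to the two packets, and when $M$ and $N$ control each other.

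Let $t,t+1$ be points of $M$. The character $\kappa$ takes the same value on the two corresponding involutions. The form $\Phi$ has rank $\min(2t+1,2f+1)$ on the part of $\sS$ that joins $t$ to a point $f$ of $N$. Its rank is even on the part that joins $t$ to an arc. By Lemma \ref{stalk},
\begin{equation} \label{sign}
\text{$\eta_{M,N}$ has opposite values at $t$ and $t+1$}\iff\text{$t+\half$ is a point of $N$}.
\end{equation}
So membership in the packet means that $N$ has a point between any two consecutive points of a block of $M$, and vice versa.

Assume this, and let $\sB$ be a block of $M$ with $l\geq1$. Condition (C1) says that $(B+k+\half,A-k-\half)$ is an arc of $N$ for $0\leq k\leq l-2$. It implies (C2) for all arcs but the innermost one, which we call $(i,j)$. By \eqref{sign}, the only possible arc of $N$ inside $(i,j)$ is $(i+\half,j-\half)$. If it is present, (C2) holds. If it is not, (C2) says that $i+\half$ and $j-\half$ are points of $N$.

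The pair therefore lies in the two packets and is distinguished if and only if every block $\sB$ of either parameter has the following property.
\begin{quote}
$(*)$ For some $l'\geq0$ in $\{l(\sB),\,l(\sB)-1\}$, the other parameter has the arcs $(B+k+\half,A-k-\half)$ for $0\leq k<l'$, and has points at all remaining positions of $\sB^\circ$.
\end{quote}
This requires every block to be covered, which we now assume.

Suppose that $(*)$ holds for all blocks and that $l(\sB)\geq1$. If $B$ or $A$ lies in the interior of a block $\sB'$ of the other parameter, apply $(*)$ to $\sB'$. The arc $(B,A)$ must be one of the arcs listed there. It is the first of them, since no arc of its own parameter contains it. So $\sB=\sB'^\circ$. Otherwise no block of the other parameter meets both $\sB^\circ$ and its complement, and so $\sB^\circ$ is a union of blocks.

If $\sB^\circ$ is a union of two or more blocks, then $(B+\half,A-\half)$ is not an arc. So $(*)$ for $\sB$ says that $l(\sB)\leq1$ and that $l$ vanishes on those blocks. If $\sB^\circ$ is a single block, then $(*)$ for $\sB$ says that $l(\sB)-l(\sB^\circ)\in\{0,1\}$. This proves conditions (1)--(3).

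Conversely, assume (1)--(3). We have just checked $(*)$ for each $\sB$ whose interior is a union of blocks, and it holds for the blocks in that union as well. The ends of such a $\sB$ lie in the interior of no block. Hence the interior of any remaining block meets neither $\sB$ nor $\sB^\circ$. It consists of points, and $(*)$ holds with $l=0$.

For the same reason, the choices attached to different $\sB$ are independent. In case (2) there are two choices. In case (1), the sum $l(\sB)+l(\sB^\circ)$ takes each of the values $0,1,\ldots,b-1$ exactly once, so there are $b$ choices. This gives the product formula.
\end{proof}

\begin{cor} \label{conj71}
Every distinguished pair in Theorem \ref{main} belongs to the packets of a relevant pair of A-parameters.
\end{cor}

\begin{proof}
Keep the pairs $\sB,\sB^\circ$ of case (1). In case (2) with $l(\sB)=1$, merge the blocks in $\sB^\circ$ into one. By \eqref{sign}, the label alternates on the merged block. All remaining blocks have $l=0$, and we split them into blocks of size one. The new parameters are regular and relevant, and their packets contain $\pi$ and $\sigma$.
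\end{proof}

\subsection{Discrete co-tempered packets}
\begin{proof}[Proof of Theorem \ref{cotemp}]
We first identify the sheaves of the packet, following \cite{EM}. The dual space $\FX_M^*$ consists of the skew-adjoint operators of degree $-1$. After relabelling $M_a$ as $M_{a^*}$, it is again the Vogan variety of $\lambda_M$. The Fourier transform commutes with induction and preserves cuspidality. It therefore carries $\CL_\chi$ to a complex of the same kind for the sequence $(a_1^*,\ldots,a_n^*)$.

Let $\pi^\dagger$ be the representation attached to the Fourier transform of $\IC(\pi)$. By Theorem \ref{KL}, its cuspidal exponents are the negatives of those of $\pi$. The same is true of the Aubert-Zelevinsky dual of $\pi$. By Casselman's criterion, one of the two is tempered if and only if the other is. Hence $\pi$ belongs to the co-tempered packet if and only if the Fourier transform of $\IC(\pi)$ has full support.

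Up to a shift and the twist by $\kappa$, the Fourier transform of $\CG$ is $\mathsf{m}_!\overline{\mathbb{Q}}_\ell$, where
\[
\mathsf{m}:\sS\to\FX^*,\qquad \mathsf{m}(v)=(-v^*v,vv^*).
\]
Let $y$ lie in the open orbit of $\FX^*$. It has one Jordan block of size $b$, centred at degree $\rho$, for each summand $\rho\boxtimes S_1\boxtimes S_b$. We show that $\mathsf{m}^{-1}(y)$ is empty if the pair is not relevant, and has $2^r$ points otherwise.

Let $v\in\mathsf{m}^{-1}(y)$, and decompose the operator $v+v^*$ on $M\oplus N$ into graded Jordan strings. A string of length at least two consists of one Jordan block of $y_M$ and one of $y_N$. Both are centred, so their sizes differ by exactly one. Hence the pair is relevant. Conversely, a relevant pair gives such a $v$, by \cite[\S4]{GGP2}.

The parameters are multiplicity free, so the matching is unique. All points of the fibre therefore define isomorphic graded modules with forms, and lie in one $L$-orbit. So the fibre is one orbit under the stabilizer of $y$. This stabilizer is a product of groups $\{\pm1\}$, one for each summand, while the stabilizer of $v$ has one factor for each string. The fibre thus has $2^r$ points.

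On the open orbit, $\mathsf{m}_!\overline{\mathbb{Q}}_\ell$ is consequently zero, or a pure local system of rank $2^r$. Its simple constituents have rank one. By Proposition \ref{weights}(2), they all come from pairs of spaces $V,V'$ as in Section \ref{sec-P}. Proposition \ref{weights}(1) and Theorem \ref{test} show that the total multiplicity equals this rank.
\end{proof}

\end{document}
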